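\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}

\title{Arithmeticity of the Monodromy\\ for Integrals of Selberg Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an integral of Selberg type with rational exponents has arithmetic monodromy on the nondegenerate part of its twisted homology, as soon as each kind of marked point occurs sufficiently often. The exponents are otherwise arbitrary, so the result applies to the integrals solving the KZ equation for every simple Lie algebra at every rational level. It follows from a theorem in which the Selberg kernel is replaced by any semisimple integral local system on a configuration space, whose own monodromy may be thin. The unipotent elements needed for the proof are obtained from Brunnian braids.
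\end{abstract}

\section{Introduction}

The Euler integral
\begin{equation}\label{eq:euler}
\int \prod_{i=1}^M (z-y_i)^{\alpha_i}\,{\rm d}z
\end{equation}
represents the Gauss hypergeometric function when $M=3$. If the exponents are rational, its monodromy group preserves a lattice. Griffiths and Schmid \cite{GS} asked whether monodromy groups coming from algebraic geometry are \emph{arithmetic}, i.e., of finite index in the integral points of their Zariski closures. They need not be, and those which are not are called \emph{thin} \cite{Sar}. Thin groups already occur for \eqref{eq:euler} with small $M$ \cite{DM,Mc}. For large $M$ the following is known, the case $d=2$ being due to A'Campo \cite{AC}.

\begin{Proposition}[Venkataramana \cite{Ve2,Ve3}]\label{prop:Ve}
Suppose that all $\alpha_i$ have exact denominator $d$. If $M\ge 2d+1$, then the monodromy group of \eqref{eq:euler} is arithmetic.
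\end{Proposition}

The multivariable counterpart of \eqref{eq:euler} is the \emph{integral of Selberg type}, with kernel
\begin{equation}\label{eq:Phi}
\Phi(z;y):=\prod_{a=1}^N\prod_{i=1}^M(z_a-y_i)^{\alpha_{ai}}\prod_{1\le a<b\le N}(z_a-z_b)^{\gamma_{ab}}.
\end{equation}
In the symmetric case with $M=3$, its contiguous relations were found by Forrester and Ito \cite{FI}, and their $q$-analog, together with the related $q$-KZ equation, was made explicit by Ito \cite{Ito}. Contiguous relations identify the monodromy representations for exponents that differ by integers, but they do not tell us what the monodromy group is. The aim of this paper is to answer the question of Griffiths and Schmid for the general kernel \eqref{eq:Phi} when there are many marked points.

Suppose that all exponents in \eqref{eq:Phi} are rational. Then $\Phi$ defines a local system of rank one over a cyclotomic field on the complement of all the hyperplanes $z_a=y_i$ and $z_a=z_b$. Let $V(\Phi)$ be its $N$th homology modulo the radical of the intersection form, regarded as a vector space over $\QQ$. For nonresonant exponents the radical is zero \cite{AK}. We say that $y_i$ and $y_j$ are \emph{of the same kind} if $\alpha_{ai}-\alpha_{aj}\in\ZZ$ for all $a$.

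\begin{Theorem}\label{thm:Selberg}
Let $d\ge2$ be a common denominator of the $\alpha_{ai}$.
\begin{enumerate}
\item[$(1)$] If more than $2N(d+1)$ of the points $y_i$ are of one kind, then the monodromy group on $V(\Phi)$ obtained by moving these points is arithmetic.
\item[$(2)$] If this holds for every kind that occurs, then the whole monodromy group on $V(\Phi)$ is arithmetic.
\end{enumerate}
\end{Theorem}

The bound does not involve the $\gamma_{ab}$. Schechtman and Varchenko \cite{SV} solved the KZ equation of a Lie algebra $\mathfrak g$, with highest weights $\lambda_1,\dots,\lambda_M$ and parameter $\kappa$, by integrals with
\[
\alpha_{ai}=-(\beta_a,\lambda_i)/\kappa,\qquad \gamma_{ab}=(\beta_a,\beta_b)/\kappa,
\]
where $\beta_1,\dots,\beta_N$ are simple roots, repetitions being allowed. Hence we have the following.

\begin{Corollary}
Let $\mathfrak g$ be a simple Lie algebra or a symmetrizable Kac--Moody algebra, with a rational invariant form. Let $\kappa\in\QQ\setminus\{0\}$, let the $\lambda_i$ be integral weights, and let $d$ be as above. If each $\lambda_i$ occurs more than $2N(d+1)$ times among $\lambda_1,\dots,\lambda_M$, then the Schechtman--Varchenko integrals have arithmetic monodromy on $V(\Phi)$, and on every subrepresentation of it.
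\end{Corollary}

A variable $z_a$ may have integer exponent at the repeated points. This happens, for instance, for fundamental weights whenever $\mathfrak g$ has rank at least two. If we integrate over such variables first, the remaining kernel is no longer a product of powers. We therefore allow an arbitrary multivalued kernel $\Psi$, and study
\begin{equation}\label{eq:transform}
\int\Psi(z_1,\dots,z_n)\prod_{a=1}^n p_x(z_a)^{\alpha_a}\,{\rm d}z_1\cdots{\rm d}z_n,\qquad p_x(z):=\prod_{i=1}^m(z-x_i).
\end{equation}

To be precise, fix a finite set $Z\subset\CC$ and put $\Sigma=\CC\setminus Z$. Let $C_n(\Sigma)$ be the space of $n$ distinct unordered points of $\Sigma$, and let $\pi_n$ be its fundamental group. Let $Y_n$ be the space of unordered $n$-tuples of pairs $(z_a,u_a)\in\Sigma\times\CC^*$ with distinct $z_a$. Then
\[
\Pi_n:=\pi_1(Y_n)=\ZZ^n\rtimes\pi_n,
\]
where the generator $s_a$ of $\ZZ^n$ is the loop of $u_a$ around $0$. We call a finite-dimensional representation $H$ of $\Pi_n$ over $\QQ$ \emph{admissible} if it is semisimple, preserves a lattice, and satisfies
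\begin{equation}\label{eq:s}
1+s_a+\dots+s_a^{d-1}=0,\qquad a=1,\dots,n.
\end{equation}
For \eqref{eq:transform}, the condition \eqref{eq:s} says that $d\alpha_a\in\ZZ$ and $\alpha_a\notin\ZZ$. For $x\in C_m(\Sigma)$, let $\cL$ be the pullback of $H$ to $C_n(\Sigma\setminus x)$ under $u_a=p_x(z_a)$, and set
\begin{equation}\label{eq:V}
V_m(H):=\im\big(H_n(C_n(\Sigma\setminus x),\cL)\to H_n^{\lf}(C_n(\Sigma\setminus x),\cL)\big),
\end{equation}
where $H^{\lf}$ is locally finite homology. The braid group $G:=\pi_1(C_m(\Sigma))$ acts on $V_m(H)$. Our main result is the following. Here a central torus of the Zariski closure is disregarded, see Section~\ref{sec:2}.

\begin{Theorem}\label{thm:main}
Let $H$ be admissible and $m>2n(d+1)$. Then the image of $G$ in $\mathrm{GL}(V_m(H))$ is arithmetic.
\end{Theorem}

The image of $\Pi_n$ in $\mathrm{GL}(H)$ may be finite, arithmetic or thin, and $H$ need not be of geometric origin.

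Next we identify the group when the variables cannot be split into two non-interacting sets. For $1\le k<n$, let $\pi_{k,n-k}\subset\pi_n$ be the subgroup preserving the set of the first $k$ points, and let $N_k$ be the kernel of $\pi_{k,n-k}\to\pi_k\times\pi_{n-k}$. We call $H$ \emph{connected} if no $N_k$ fixes a nonzero vector of $H$.

Let $\cA$ be the image of $\QQ[\Pi_n]$ in $\End(H\oplus H^*)$. It is a semisimple algebra with the involution $b^*=b^{-1}$ for $b\in\Pi_n$, and it is admissible under left multiplication. The intersection form makes $V_m(\cA)$ a right $\cA$-module with a nondegenerate $(-1)^n$-Hermitian form. Let $\mathbf U$ be its unitary group, viewed over $\QQ$, and put $\mathbf S=[\mathbf U^0,\mathbf U^0]$. These groups act on $V_m(H)=V_m(\cA)\otimes_\cA H$.

\begin{Theorem}\label{thm:connected}
Let $H$ be admissible and connected, and let $m>2n(d+1)$. Then the image of $G$ in $\mathbf U$ contains a subgroup of finite index of $\mathbf S(\ZZ)$.
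\end{Theorem}

\begin{Remark}
Take $Z=\{0,1\}$, $n\ge 2$, and the kernel
\[
\prod_{a=1}^n z_a^{\alpha-1}(1-z_a)^{\beta-1}p_x(z_a)^{\gamma-1}\prod_{a<b}|z_a-z_b|^{2\tau}
\]
with rational exponents and $\gamma\notin\ZZ$. For $m=1$ this is the kernel of \cite[Proposition~1.1]{Ito}, and for general $m$ it is that of Kaneko \cite{Kan}. The corresponding braid group representations go back to Lawrence \cite{La}. Here $H=\cA$ is a cyclotomic field, and $H$ is connected exactly when $2\tau\notin\ZZ$. In that case $\mathbf S$ is the special unitary group of the intersection form.
\end{Remark}

\begin{Remark}
Our theorems say nothing about small $m$, in particular about $m=1$, nor about the radical of the intersection form. Some lower bound on $m$ is needed, but we do not claim that ours is sharp.
\end{Remark}

The plan of producing two opposite unipotent radicals from sets of $d$ points with trivial total monodromy is Venkataramana's \cite{Ve2}. Eichler transformations over group algebras were used for the first homology of surfaces in \cite{Lo,GLLM}. For $n\ge2$ a Dehn twist differs from the identity by an operator of large rank, and our main task is to find a substitute for it. We use nested commutators, in a way familiar from the theory of finite type invariants of links.

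The sections are arranged as follows. Section~\ref{sec:2} fixes terminology. In Section~\ref{sec:3} we introduce the \emph{torus cycles} and state their basic properties. In Section~\ref{sec:4} we state the key Lemma~\ref{lem:key} and derive Theorem~\ref{thm:connected} from it. The lemma is proved in Section~\ref{sec:5}. Theorems~\ref{thm:main} and~\ref{thm:Selberg} are deduced in Section~\ref{sec:6}. The Appendix contains the proof that $V_m(H)$ is irreducible when $H$ is.

\section{Notation}\label{sec:2}

Let $\Gamma$ be a group of automorphisms of a finite-dimensional $\QQ$-vector space which preserves a lattice. Let $\mathbf G$ be its Zariski closure and $\mathbf D=[\mathbf G^0,\mathbf G^0]$. We call $\Gamma$ \emph{arithmetic} if it contains a subgroup of finite index of $\mathbf D(\ZZ)$. In Theorem~\ref{thm:Selberg}, $\mathbf G^0$ is semisimple by \cite[Section~4.2]{De}, so this is the usual notion. We use the following standard facts.

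\begin{enumerate}
\item[(F1)] A surjective morphism of $\QQ$-groups maps arithmetic subgroups to arithmetic subgroups \cite{Bo}. Hence arithmeticity passes from a representation to every subquotient of a sum of its tensor powers.
\item[(F2)] Let $\mathfrak l(\Gamma)$ be the set of nilpotent $X$ such that $\exp(kX)\in\Gamma$ for some integer $k\ge1$. If $\mathfrak n$ is a Lie algebra over $\QQ$ of nilpotent matrices, then $\mathfrak n\cap\mathfrak l(\Gamma)$ is a Lie subalgebra. If $\mathfrak n\subset\mathfrak l(\Gamma)$, then $\Gamma$ contains a subgroup of finite index of the integral points of $\exp\mathfrak n$ \cite[Chapter~II]{Ra1}.
\item[(F3)] Let $\mathbf D$ be almost $\QQ$-simple of $\QQ$-rank at least two, and let $\mathbf N^\pm$ be the unipotent radicals of two opposite proper parabolic $\QQ$-subgroups. Then subgroups of finite index of $\mathbf N^+(\ZZ)$ and $\mathbf N^-(\ZZ)$ generate a subgroup of finite index of $\mathbf D(\ZZ)$ \cite{Ra2,Ve1}; see also \cite{Ve2}. Moreover, subgroups of finite index of $\mathbf D(\ZZ)$ have finite abelianization \cite{Ma}.
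\end{enumerate}

For a complex manifold $U$ of dimension $n$ with a local system $\cL$, we write
\[
V(U,\cL):=\im\big(H_n(U,\cL)\to H_n^{\lf}(U,\cL)\big)\cong\im\big(H^n_c(U,\cL)\to H^n(U,\cL)\big).
\]
Its dual is $V(U,\cL^*)$. If $U$ is open in $U'$ and $\cL$ is defined on $U'$, then the map for $U$ factors through the map for $U'$. Thus
\begin{equation}\label{eq:open}
V(U,\cL)\ \text{is a subquotient of}\ V(U',\cL).
\end{equation}

Sections~\ref{sec:3}--\ref{sec:5} are topological, so there we may place $Z$ and $x_1<\dots<x_m$ on the real axis, with $Z$ to the left of $x_1$. We enclose them in a rectangle $Q$ which contains its left, right and bottom sides, but not its closed top side. Elements of $G$ are represented by homeomorphisms supported in the interior of $Q$. The lift of such a homeomorphism to $\cL$ is the unique one which is the identity over configurations near the boundary.

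The configurations in the upper half-plane with distinct real parts form a contractible set. Over this set we identify $\cL$ with $H$, using one branch of $\log p_x$, and we number the points from left to right. We denote by $\sigma_k\in\pi_n$ the half twist of the $k$th and $(k+1)$th points. We regard $\Pi_k$ as a subgroup of $\Pi_n$ by letting the first $k$ points move in a left half-plane which contains $Z$ but not the other $n-k$ points. It commutes with $\sigma_{k+1},\dots,\sigma_{n-1}$.

\section{Torus cycles}\label{sec:3}

In Sections~\ref{sec:3}--\ref{sec:5} we assume $m>2n(d+1)$, and we put $V=V_m(\cA)$ and $\eta=(-1)^n$. The pairing $(a,b)\mapsto a^*b$ of coefficients gives the intersection form on $V$. It satisfies
\[
\la va,wb\ra=a^*\la v,w\ra b,\qquad \la w,v\ra=\eta\la v,w\ra^*.
\]
The number $\la v,w\ra$ is also defined when $v$ is a compact cycle and $w$ is only locally finite.

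A \emph{cluster} is a closed disc in $\Sigma$ which contains exactly $d$ points of $x$, all in its interior. A \emph{system} is a set $J$ of $n$ disjoint clusters. The product $T_J$ of their boundary circles is a torus in $C_n(\Sigma\setminus x)$. Since $s_a^d=1$, the local system $\cL$ is constant on $T_J$. So $T_J$ defines a class $e_J\in V$, which we call a \emph{torus cycle}. The submodule $e_J\cA$ is independent of all choices, and $g(e_J\cA)=e_{gJ}\cA$ for $g\in G$. For discs centered on the real axis we normalize $e_J$ to have coefficient $1$ at the highest points of the circles. Any two ordered collections of $2n$ disjoint clusters are related by an element of $G$.

A \emph{block} is a set of $d+1$ consecutive points of $x$, together with a vertical strip containing no other point of $Z\cup x$. Fix $2n$ disjoint blocks, numbered from left to right. Let $\Delta_c$ be a round disc around the first $d$ points of the $c$th block, and $\Delta'_c$ one around its last $d$ points. We may take the $\Delta_c$ to be very small. A \emph{cabled braid} is an element of $G$ obtained by translating the discs $\Delta_c$ in $\Sigma$, so that they return to the same set of positions, while the other points of $x$ stay fixed.

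\begin{Lemma}\label{lem:motion}
Let $J$ be a system formed by $n$ of the discs $\Delta_c$.
\begin{enumerate}
\item[$(1)$] A cabled braid which does not move the discs of $J$ fixes $e_J$.
\item[$(2)$] For every $b\in\Pi_k$ there is a cabled braid $g$ with $ge_J=\pm e_Jb$ which moves only the first $k$ discs of $J$. These discs need not go to the right of the block of the $k$th one.
\item[$(3)$] Let one disc go once around another, approaching it along an arc in the upper half-plane. This braid fixes $e_J$ unless both discs belong to $J$. If they are the $k$th and $(k+1)$th discs of $J$, it sends $e_J$ to $e_J\sigma_k^{\pm2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Carry the torus along with the discs. Its coefficient is multiplied by the class in $\Pi_n$ of the loop traced out by the highest points. Whole clusters change the winding number of $p_x(z_a)$ by multiples of $d$, and these act trivially. This gives (1) and (3). For (2), move the discs along the $\pi_k$-component of $b$. Then correct the $\ZZ^k$-component by moving each disc around the last point of its block.
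\end{proof}

For an $n$-subset $I$ of $\{1,\dots,2n\}$, let $e_I$ and $f_I$ be the torus cycles of $\{\Delta_c\}_{c\in I}$ and $\{\Delta'_c\}_{c\in I}$, respectively.

\begin{Lemma}[orthogonality]\label{lem:orth}
After multiplying each $f_I$ by a unit of $\cA$, we have
\[
\la e_I,e_{I'}\ra=\la f_I,f_{I'}\ra=0,\qquad \la e_I,f_{I'}\ra=\delta_{II'}.
\]
\end{Lemma}

\begin{proof}
Tori belonging to different subsets are disjoint, and every torus is disjoint from a parallel copy of itself. The circles $\partial\Delta_c$ and $\partial\Delta'_c$ cross twice, with opposite signs, and $\Delta_c\cap\Delta'_c$ contains $d-1$ points of $x$. Hence $\la e_I,f_I\ra=\pm b\prod_a(1-s_a)$ for some $b\in\Pi_n$. This is a unit by \eqref{eq:s}.
\end{proof}

\begin{Proposition}\label{prop:irr}
If $H$ is admissible and irreducible, then $V_m(H)$ is an irreducible representation of $G$. Consequently, for every admissible $H$, the translates under $G$ of $e_I\cA$ span $V$.
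\end{Proposition}

The first assertion is proved in the Appendix. The second follows by decomposing $\cA$ into irreducible left ideals, since $e_Ia\ne0$ for $a\ne0$ by Lemma~\ref{lem:orth}.

\section{Eichler transformations}\label{sec:4}

For $v,w\in V$ we define a skew-adjoint operator by
\[
(v\wedge w)(u):=v\la w,u\ra-\eta\, w\la v,u\ra.
\]
Then $va\wedge w=v\wedge wa^*$, and every skew-adjoint $X$ satisfies
\begin{equation}\label{eq:bracket}
[X,v\wedge w]=Xv\wedge w+v\wedge Xw.
\end{equation}
Suppose that $e$ and $f$ are isotropic and $\la e,f\ra=1$. Then the stabilizers of $e\cA$ and $f\cA$ are opposite parabolic subgroups of $\mathbf S$. The Lie algebras of their unipotent radicals are $e\wedge e^\perp$ and $f\wedge f^\perp$. The following lemma supplies the first elements of these Lie algebras.

\begin{Lemma}[Eichler transformations]\label{lem:key}
There is a normal subgroup $G_n$ of $G$ with the following properties.
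\begin{enumerate}
\item[$(1)$] It acts trivially on $V_m(H')$ for every admissible representation $H'$ of $\Pi_r$ with $r<n$.
\item[$(2)$] Let $H$ be connected and let $\Gamma_n$ be the image of $G_n$ in $\mathbf U$. If $I$ and $J$ are systems whose $2n$ clusters are disjoint, then
\[
e_Ja\wedge e_I\in\mathfrak l(\Gamma_n)\qquad\text{for all}\quad a\in\cA.
\]
\end{enumerate}
\end{Lemma}

We postpone its proof to Section~\ref{sec:5}. Here we prove Theorem~\ref{thm:connected}, in the stronger form that $\Gamma_n$ already contains a subgroup of finite index of $\mathbf S(\ZZ)$.

\begin{proof}[Proof of Theorem \ref{thm:connected}]
Put $\mathfrak l=\mathfrak l(\Gamma_n)$, which is stable under conjugation by $G$. For a torus cycle $e$, set
\[
R(e):=\{w\in e^\perp \mid e\wedge wa\in\mathfrak l\ \text{for all}\ a\in\cA\}.
\]
By (F2) this is an $\cA$-submodule of $e^\perp$. We show that $R(e)=e^\perp$.

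Let $\nu=n(d+1)$. Form $n$ blocks from $x_1,\dots,x_\nu$ and $n$ blocks from $x_{\nu+2},\dots,x_{2\nu+1}$. Let $e,f$ and $e',f'$ be the pairs attached to these two sets of blocks by Lemma~\ref{lem:orth}. Let $P$ be the nondegenerate submodule generated by these four vectors.

By Lemma~\ref{lem:key} we have $e',f'\in R(e)$. By \eqref{eq:bracket} we have $[e\wedge e',e\wedge f'a]=e\wedge ea$, so $e\in R(e)$. Therefore
\begin{equation}\label{eq:R}
R(e)+f\cA=P\oplus\big(R(e)\cap P^\perp\big).
\end{equation}
Let $w\in R(e)\cap P^\perp$. Give $e'\cA$, $e\cA$, $P^\perp$, $f\cA$, $f'\cA$ the degrees $2,1,0,-1,-2$. The operators $e'\wedge f$ and $e\wedge wa$ belong to $\mathfrak l$, and both raise the degree by one. By (F2),
\[
[e'\wedge f,\,e\wedge wa]=\eta\,e'\wedge wa\in\mathfrak l,
\]
so that $w\in R(e')$. By symmetry and \eqref{eq:R} we obtain
\begin{equation}\label{eq:V0}
V_0:=R(e)+f\cA=R(e')+f'\cA.
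\end{equation}

The group $G$ is generated by the half twists of $x_i$ and $x_{i+1}$ and by the loops of $x_1$ around the points of $Z$. The half twists with $i\ge\nu+1$ fix $e$ and $f$. All the other generators fix $e'$ and $f'$. Thus each generator preserves one of the two expressions in \eqref{eq:V0}, and $V_0$ is stable under $G$. Since $V_0$ contains $e\cA$, Proposition~\ref{prop:irr} gives $V_0=V$. This means that $R(e)=e^\perp$. Since $f\cA$ is a translate of $e\cA$, we also have $R(f)=f^\perp$.

Hence $e\wedge e^\perp$ and $f\wedge f^\perp$ are contained in $\mathfrak l$. In view of (F2) and (F3), it remains to check the simple factors of $\mathbf S$. Each minimal $*$-stable ideal of $\cA$ contributes a classical group over a number field. Its rank is at least two, because $V$ contains $\binom{2n}{n}\ge2$ orthogonal hyperbolic planes by Lemma~\ref{lem:orth}. It is almost simple unless it is an orthogonal group in four variables. That would require the ideal to be a field with trivial involution and $\eta=1$. But then $n$ is even and there are at least six hyperbolic planes. So (F3) applies to every factor.
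\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:5}

We first recall a basis of locally finite homology, of the kind used by Bigelow \cite{Bi}. Let $S$ be obtained from $Q$ by removing finitely many disjoint points and closed discs centered on the real axis. From each of them draw the open vertical \emph{ray} up to the top side, and let $K$ be the union of the rays. The components of $C_r(K)$ are open cells of dimension $r$. A cell is specified by the number of points on each ray.

\begin{Lemma}\label{lem:cells}
For every local system $\cL$ on $C_r(S)$, the natural map
\[
H_r^{\lf}(C_r(K),\cL)\to H_r^{\lf}(C_r(S),\cL)
\]
is an isomorphism.
\end{Lemma}

\begin{proof}
The complement of $C_r(K)$ is filtered with strata $C_{r-i}(K)\times C_i(S\setminus K)$, $i\ge1$. The surface $S\setminus K$ is homeomorphic to a closed half-plane. The height of the lowest point therefore splits off a factor $[0,\infty)$ from each stratum, and the locally finite homology of the stratum vanishes in all degrees.
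\end{proof}

From now on $S=Q\setminus(Z\cup x)$. A cabled braid of $\Delta_1,\dots,\Delta_{2k}$ is called \emph{Brunnian} if each disc returns to its place, and the motion becomes null-homotopic when any one of these discs is ignored.

\begin{Lemma}\label{lem:brunnian}
Let $\beta$ be a Brunnian braid of $2k$ clusters. Let $\cL$ come from a representation of $\Pi_r$ in which $s_a^d=1$, and let $w\in H_r^{\lf}(C_r(S),\cL)$.
\begin{enumerate}
\item[$(1)$] If $w$ is a cell with no point on the rays of $\Delta_c$, where $c\le 2k$, then every cell occurring in $(\beta-1)w$ has a point on these rays.
\item[$(2)$] If $r<k$, then $\beta w=w$.
\item[$(3)$] If $r=k$ and $w$ has intersection number zero with every torus formed by $k$ of the $2k$ clusters, then $\beta w=w$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\rho_c$ be the restriction to the open subset $C_r(S\setminus\Delta_c)$. It commutes with $\beta$. By Lemma~\ref{lem:cells}, applied to a narrow strip around $\Delta_c$, it preserves the number of points above $\Delta_c$. It is injective on the span of the cells for which this number is zero. Hence
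\begin{equation}\label{eq:rho}
\rho_c(w')=0\quad\Longrightarrow\quad\text{every cell of $w'$ has a point on the rays of $\Delta_c$}.
\end{equation}

Since $s_a^d=1$, the local system on $C_r(S\setminus\Delta_c)$ extends to $C_r(S\cup\Delta_c)$. There $\beta$ is isotopic to the identity relative to the boundary, so it acts trivially on homology. The cell $w$ in (1) is also a cell of $C_r(S\cup\Delta_c)$, with the same restriction. Thus $\rho_c((\beta-1)w)=0$, and (1) follows from \eqref{eq:rho}.

By (1), $\beta$ fixes every cell which leaves more than $r$ of the $2k$ clusters unoccupied. This proves (2).

For (3) we may now assume that $w$ is a combination of cells with exactly one point above each of $k$ given clusters. Indeed, such cells meet the torus of these $k$ clusters and none of the other tori, and all remaining cells meet no torus. The hypothesis says that the coefficients of $w$ add up to zero. So $w$ is a sum of differences $w'$ of two cells which have equal coefficients and differ only in the choice of the ray above one cluster $\Delta_c$. We have $\rho_c(w')=0$, and hence $\rho_c((\beta-1)w')=0$. By \eqref{eq:rho} and (1), a cell of $(\beta-1)w'$ must occupy $\Delta_c$ as well as the $k$ unoccupied clusters. It has only $k$ points, so $(\beta-1)w'=0$.
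\end{proof}

We define $G_n$ to be the normal closure in $G$ of the Brunnian braids of $2n$ clusters. Since $V_m(H')$ is a subquotient of $H^{\lf}_r(C_r(S),\cL)$, Lemma~\ref{lem:brunnian}(2) proves part (1) of Lemma~\ref{lem:key}.

Next we construct Brunnian braids that act nontrivially. We take $n$ points and coefficients in $\cA$, and put
\[
I=\{1,3,\dots,2n-1\},\qquad J=\{2,4,\dots,2n\}.
\]
For $0\le k\le n$, let $\xi_k$ be the product of the circles $\partial\Delta_2,\partial\Delta_4,\dots,\partial\Delta_{2k}$ and the first rays of $\Delta_{2k+1},\Delta_{2k+3},\dots,\Delta_{2n-1}$, with coefficient $1$. Thus $\xi_0$ is a cell and $\xi_n=e_J$. Let $Q_k$ be the part of $Q$ up to and including the block $2k$. We consider the elements
\begin{equation}\label{eq:j}
j_k=b_k(\sigma_{k-1}^2-1)b_{k-1}\cdots b_2(\sigma_1^2-1)b_1\in\cA,\qquad b_i\in\Pi_i.
\end{equation}

\begin{Lemma}\label{lem:construct}
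For every $j_k$ as in \eqref{eq:j}, there is a Brunnian braid $\beta$ of $\Delta_1,\dots,\Delta_{2k}$ in $Q_k$ such that
\[
\beta\xi_0=\xi_0\pm\xi_kj_k.
\]
\end{Lemma}

\begin{proof}
Let $\lambda_c$ be the cabled braid in which $\Delta_{c+1}$ goes once around $\Delta_c$, as in Lemma~\ref{lem:motion}(3). It is the Dehn twist about a curve enclosing both discs, multiplied by the inverse twists about their boundaries. Consider a one-dimensional cycle $w$, for a local system with trivial monodromy around both discs. The Picard--Lefschetz formula for the three twists gives
\begin{equation}\label{eq:PL}
\lambda_cw=w\pm\big(\partial\Delta_{c+1}\,\la\partial\Delta_c,w\ra+\partial\Delta_c\,\la\partial\Delta_{c+1},w\ra\big).
\end{equation}
In particular $\lambda_1\xi_0=\xi_0\pm\xi_1$. It now suffices to realize two operations. Suppose that $\beta$ is a Brunnian braid of $\Delta_1,\dots,\Delta_{2k}$ in $Q_k$ with $\beta\xi_0=\xi_0+\xi_kj$, where $j\in\cA$.

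\emph{Multiplication by $b\in\Pi_k$.} Let $g$ be the motion of $\Delta_2,\Delta_4,\dots,\Delta_{2k}$ in $Q_k$ given by Lemma~\ref{lem:motion}(2). The last $n-k$ points lie on rays outside $Q_k$ and are not affected by $g$ or $\beta$. So we can apply Lemma~\ref{lem:brunnian} to the $k$ points in $Q_k$, with the coefficients restricted to $\Pi_k$.

Both $\xi_0$ and $g^{-1}\xi_0$ avoid the even discs, and $g$ fixes the torus cycle of the odd discs. Hence $(\beta-1)(g^{-1}\xi_0-\xi_0)=0$ by Lemma~\ref{lem:brunnian}(3). It follows that
\[
(g\beta g^{-1}-1)\xi_0=g(\xi_kj)=\pm\xi_kbj,
\]
and $g\beta g^{-1}$ is again Brunnian.

\emph{Multiplication by $\sigma_k^2-1$.} Put
\[
\theta=\lambda_{2k+1}^{-1}\lambda_{2k}\lambda_{2k+1}\lambda_{2k}^{-1}.
\]
This braid becomes trivial when any one of $\Delta_{2k},\Delta_{2k+1},\Delta_{2k+2}$ is ignored. It moves only one factor of the product $\xi_kj$, namely the ray $w$ of $\Delta_{2k+1}$. We may therefore compute with one-dimensional cycles in the blocks $2k$, $2k+1$, $2k+2$, outside a small neighborhood of $\Delta_{2k}$.

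Since the $k$th point lies on $\partial\Delta_{2k}$, the braid $\lambda_{2k}$ multiplies the cycle $\partial\Delta_{2k+1}$ by $T=\sigma_k^{\pm2}$. It fixes $\partial\Delta_{2k+2}$. Thus the intersection numbers of $w$ and $\lambda_{2k}^{-1}w$ with $\partial\Delta_{2k+1}$ are $j$ and $T^{-1}j$, up to a common sign, and both cycles avoid $\partial\Delta_{2k+2}$. Applying \eqref{eq:PL} to $\lambda_{2k+1}^{\pm1}$, we obtain
\begin{equation}\label{eq:theta}
\theta(\xi_kj)=\xi_kj\pm\xi_{k+1}(T^{-1}-1)j.
\end{equation}
The cycle $\xi_0$ has no point on $\partial\Delta_{2k}$, so the same computation with $T=1$ gives $\theta\xi_0=\xi_0$. Moreover, $\beta$ fixes $\xi_{k+1}$. Indeed, the part of $\xi_{k+1}$ in $Q_k$ is the torus of the even discs, and their motion is null-homotopic once the cluster $\Delta_1$ is ignored.

The commutator $\beta'=\beta^{-1}\theta\beta\theta^{-1}$ is a Brunnian braid of $2k+2$ clusters in $Q_{k+1}$. By \eqref{eq:theta},
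\[
\beta'\xi_0=\beta^{-1}\big(\xi_0+\xi_kj\pm\xi_{k+1}(T^{-1}-1)j\big)=\xi_0\pm\xi_{k+1}(T^{-1}-1)j.
\]
Finally, $T^{-1}-1$ equals $\sigma_k^2-1$ up to a left factor in $\pm\Pi_{k+1}$, which is absorbed by the first operation.
\end{proof}

Connectedness is used only through the next lemma.

\begin{Lemma}\label{lem:ideal}
If $H$ is connected, then the right ideals $j_n\cA$ add up to $\cA$.
\end{Lemma}

\begin{proof}
Let $w=\{w_{k+1},\dots,w_n\}$ be the last $n-k$ points of the base configuration. By the exact sequence of the Fadell--Neuwirth fibration,
\[
N_k=\ker\big(\pi_1(C_k(\Sigma\setminus w))\to\pi_k\big).
\]
The group $\pi_1(C_k(\Sigma\setminus w))$ is generated by its subgroup $\pi_k$ and by loops of the $k$th point around the $w_l$. Hence $N_k$ is generated by the $\pi_k$-conjugates of these loops. The loops are conjugates of $\sigma_k^2$ by words in $\sigma_{k+1},\dots,\sigma_{n-1}$. So $N_k$ is generated by the conjugates of $\sigma_k^2$ under $\Lambda_k:=\la\pi_k,\sigma_{k+1},\dots,\sigma_{n-1}\ra$.

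By Clifford's theorem $H$ is semisimple under $N_k$. Hence $N_k$ fixes no nonzero vector in $H^*$ either, nor in $\cA$.

Let $\cA'$ be a simple factor of $\cA$, and let $M_k$ be the sum of all $j_k\cA'$. Then $M_1=\cA'$, the space $M_k$ is stable under left multiplication by $\Lambda_k$, and $M_{k+1}\supset(\sigma_k^2-1)M_k$. If $M_{k+1}=0$, then $N_k$ fixes $M_k$ pointwise, so $M_k=0$. Therefore $M_n\ne0$. As $M_n$ is a two-sided ideal, it equals $\cA'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}$(2)$]
Since $G_n$ is normal, it is enough to treat the above $I$ and $J$. Let $E$ be the sum of the $e_L\cA$, where $L$ runs over the $n$-subsets of $\{1,\dots,2n\}$. We write $\bar L$ for the complement of $L$.

Let $\beta$ be a Brunnian braid of the $2n$ clusters. By Lemma~\ref{lem:brunnian}(3) it fixes $E^\perp$. Since it is unitary, $(\beta-1)V\subset E$. By the same lemma, $(\beta-1)f_L=\pm(\beta-1)w_L$, where $w_L$ is the cell formed by the first rays of the clusters in $L$. By Lemma~\ref{lem:brunnian}(1), every cell of this class has exactly one point above each cluster in $\bar L$. So the class is orthogonal to $f_{L'}$ unless $L'=\bar L$. Consequently $X=\beta-1$ acts on $V$ as
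\begin{equation}\label{eq:X}
X=\sum_L e_{\bar L}\,a_L\la e_L,\,\cdot\,\ra,\qquad a_L\in\cA.
\end{equation}

The product of two operators of the form \eqref{eq:X} is zero. Hence the operators $\beta-1$ are skew-adjoint and form an additive group. Their $\QQ$-span $\mathfrak b$ is contained in $\mathfrak l(\Gamma_n)$, and is stable under conjugation by cabled braids.

By Lemma~\ref{lem:construct}, the coefficient $a_I$ takes every value $j_n$ on $\mathfrak b$. By Lemma~\ref{lem:motion}, conjugation by motions of the odd discs multiplies $a_I$ on the right by arbitrary elements of $\Pi_n$, up to sign. By Lemma~\ref{lem:ideal}, $a_I$ therefore takes every value in $\cA$.

It remains to remove the unwanted terms of \eqref{eq:X}. Call $X\in\mathfrak b$ \emph{$k$-aligned} if $a_L=0$ unless $L$ contains all or none of $2,4,\dots,2k$. Every $X$ is $1$-aligned. Lemma~\ref{lem:motion} gives two operations on $k$-aligned elements.
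\begin{itemize}
\item Conjugation by a motion of $\Delta_2,\Delta_4,\dots,\Delta_{2k}$ preserves $k$-alignment. It replaces $a_I$ by $\pm ba_I$, where $b\in\Pi_k$ can be prescribed.
\item Let $\mu$ be the braid in which $\Delta_{2k+2}$ goes around $\Delta_{2k}$. It commutes with the terms of \eqref{eq:X} in which $L$ contains exactly one of $2k$ and $2k+2$. Hence $\mu X\mu^{-1}-X$ is $(k+1)$-aligned. For a suitable orientation of $\mu$, its coefficient at $I$ is $(\sigma_k^2-1)a_I$.
\end{itemize}
Alternating them, we obtain $n$-aligned elements whose coefficient at $I$ is $j_na$, with $j_n$ and $a\in\cA$ arbitrary. Using Lemma~\ref{lem:ideal} once more, we find for every $a\in\cA$ an $n$-aligned $X\in\mathfrak b$ with $a_I=a$. Only $L=I$ and $L=J$ occur in it. Since $X$ is skew-adjoint, $X=e_Ja\wedge e_I$.
\end{proof}

\section{The general kernel}\label{sec:6}

We first treat several numbers of variables at once.

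\begin{Lemma}\label{lem:joint}
Let $m>2n(d+1)$. For $k=1,\dots,n$, let $H_k$ be a connected admissible representation of $\Pi_k$, possibly zero. Then the image of $G$ on $\bigoplus_kV_m(H_k)$ is arithmetic.
\end{Lemma}

\begin{proof}
Let $\mathbf U_k$ and $\mathbf S_k$ be the groups attached to $H_k$, and let $G^0\subset G$ be the preimage of $\prod_k\mathbf U_k^0$. By Lemma~\ref{lem:key}(1), the commutator subgroup of $G_k\cap G^0$ is mapped into $\prod_{l\ge k}\mathbf S_l(\ZZ)$. By Section~\ref{sec:4} and the last statement of (F3), its projection to $\mathbf S_k(\ZZ)$ has finite index. By descending induction on $k$, the image of $G$ contains a subgroup of finite index of $\prod_k\mathbf S_k(\ZZ)$. So this image is arithmetic, and (F1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:joint} and (F1), it suffices to show that $V_m(H)$ is a subquotient of a sum of tensor products of spaces $V_m(H')$, where each $H'$ is a connected admissible representation of some $\Pi_k$, $k\le n$. We use induction on $n$. We may assume that $H$ is irreducible and that $H^{N_k}\ne0$ for some $k$.

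The group $\Pi_{k,n-k}=\ZZ^n\rtimes\pi_{k,n-k}$ acts on $H^{N_k}$ through $\Pi_k\times\Pi_{n-k}$. An irreducible subrepresentation of $H^{N_k}$ is a quotient of $H'\otimes H''$, where $H'$ and $H''$ are irreducible constituents of its restrictions to the two factors. These are admissible. By Frobenius reciprocity, $H$ is a quotient of the representation $\tilde H$ of $\Pi_n$ induced from $H'\otimes H''$. As $\tilde H$ is semisimple, $H$ is a direct summand of it.

The space $V_m(\tilde H)$ can be computed on the covering of $C_n(\Sigma\setminus x)$ in which $k$ of the points are distinguished. This covering is an open subset of $C_k(\Sigma\setminus x)\times C_{n-k}(\Sigma\setminus x)$, and the local system is the restriction of $\cL'\boxtimes\cL''$. By \eqref{eq:open} and the K\"unneth formula, $V_m(\tilde H)$ is a subquotient of $V_m(H')\otimes V_m(H'')$. This completes the induction.
\end{proof}

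\begin{proof}[Proof of Theorem \ref{thm:Selberg}]
(1) Denote the points of the given kind by $x_1,\dots,x_m$, and let $Z$ be the set of the other points. Allowing the $x_i$ to be permuted changes the group only by a finite index. Up to a rational factor we have
\[
\Phi=\Psi(z)\prod_{a=1}^n p_x(z_a)^{\alpha_a},
\]
where $\Psi$ does not depend on $x$, and $z_1,\dots,z_n$ are the variables whose exponent $\alpha_a$ at the $x_i$ is not an integer. Write $F_N(\Sigma)$ for the ordered configuration space, and $\mathcal F$ for the local system of $\Psi$ on it. Put
\[
U':=\{z\in F_N(\Sigma)\mid z_1,\dots,z_n\notin x\}.
\]
By \eqref{eq:open}, $V(\Phi)$ is a subquotient of $V(U',\Phi)$. If $n=0$, the monodromy is therefore trivial.

Suppose $n\ge1$. For the fiber bundle $q\colon F_N(\Sigma)\to F_n(\Sigma)$, set
\[
\mathcal H:=\im\big(R^{N-n}q_!\mathcal F\to R^{N-n}q_*\mathcal F\big).
\]
This local system preserves a lattice, and it is semisimple by \cite[Section~4.2]{De}. Tensor it, over the cyclotomic field, with the local system of $\prod_au_a^{\alpha_a}$, and take the direct image on $Y_n$. The result is an admissible representation $H$.

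The fibers of $q$ and the base $F_n(\Sigma\setminus x)$ are smooth and affine. So their cohomology vanishes above the middle degree, and their compactly supported cohomology vanishes below it. Omitting the twist by $\prod_ap_x(z_a)^{\alpha_a}$ from the notation, we obtain from the Leray spectral sequences
\begin{gather*}
H^N_c(U',\Phi)=H^n_c\big(F_n(\Sigma\setminus x),R^{N-n}q_!\mathcal F\big),\\
H^N(U',\Phi)=H^n\big(F_n(\Sigma\setminus x),R^{N-n}q_*\mathcal F\big).
\end{gather*}
The natural map between these spaces factors through the map $H^n_c\to H^n$ with coefficients in $\mathcal H$, whose image is $V_m(H)$. Thus $V(\Phi)$ is a subquotient of $V_m(H)$. Since $n\le N$, Theorem~\ref{thm:main} and (F1) prove (1).

(2) The pure braids that move only the points of one kind form a normal subgroup of the pure braid group, and these subgroups generate it. Let $\mathbf G$ be the Zariski closure of the whole monodromy group, and let the $\mathbf G_i$ be the closures of the images of these subgroups. The normal subgroups $\mathbf G_i^0$ generate $\mathbf G^0$, which is semisimple. Hence every almost $\QQ$-simple factor of $\mathbf G^0$ lies in some $\mathbf G_i^0$. By (1), the monodromy group contains a subgroup of finite index of the integral points of each factor. It is therefore arithmetic.
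\end{proof}

\appendix
\section{Appendix}

Here we prove the first assertion of Proposition~\ref{prop:irr}. The argument is a topological form of the second moment method of Katz \cite{Katz}. We use the decomposition theorem: under a projective morphism, the direct image of the intersection complex of a semisimple complex local system is a direct sum of shifted semisimple perverse sheaves. This is due to \cite{BBD} for local systems of geometric origin, and to Sabbah and Mochizuki \cite{Sab,Mo} in general.

Let $\cX$ be the space of disjoint pairs $(z,x)\in C_n(\Sigma)\times C_m(\Sigma)$, with the projection $p$ to $C_m(\Sigma)$. Let $\cX^{(2)}$ be its fiber square over $C_m(\Sigma)$, with points $(z,z',x)$. The map $\pi_1(\cX)\to\Pi_n$ is surjective.

\begin{Lemma}\label{lem:moment}
If $m>4n$, then $\dim H^{2n}(\cX^{(2)},\cL\boxtimes\cL^*)\le\dim\End_{\Pi_n}(H)$.
\end{Lemma}

\begin{proof}
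By Poincar\'e duality we have to bound $H_c^{2m+2n}(\cX^{(2)},\cL^*\boxtimes\cL)$. The closed subset $z=z'$ is $\cX$, of complex dimension $m+n$. It contributes the coinvariants of $H^*\otimes H$, whose dimension is $\dim\End_{\Pi_n}(H)$. We show that the open subset $z\ne z'$ contributes nothing.

The fiber over $(z,z')$ is $C_m(\Sigma')$, where $\Sigma'=\Sigma\setminus(z\cup z')$. Over $\CC$, the local system on it is a sum of systems $\prod_i\chi(x_i)$ with $\chi$ of rank one on $\Sigma'$. Each $\chi$ is nontrivial around a point of $z\setminus z'$, by \eqref{eq:s}. Hence $H^2_c(\Sigma',\chi)=0$.

The compactly supported cohomology of the ordered configuration space is computed by a spectral sequence indexed by the set partitions of $\{1,\dots,m\}$ \cite{Pe}. A part of size $b$ contributes copies of $H_c^*(\Sigma',\chi^b)$, with degrees raised by $b-1$. These degrees are at most $1$ if $b=1$, and at most $b+1\le3b/2$ if $b\ge2$. So $H^j_c$ of the fiber vanishes for $j>3m/2$. The base has real dimension $4n$, and $3m/2+4n<2m+2n$.
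\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irr}]
Put $W=V_m(H)$. It is nonzero by Lemma~\ref{lem:orth}, and $W^*=V_m(H^*)$. Semisimplicity and dimensions may be checked over $\CC$.

Compactify $p$ by $\bar p\colon\operatorname{Sym}^n\mathbb P^1\times C_m(\Sigma)\to C_m(\Sigma)$. The natural map factors as
\[
Rp_!\cL\to R\bar p_*\mathrm{IC}(\cL)\to Rp_*\cL,
\]
where $\mathrm{IC}(\cL)$ is normalized to restrict to $\cL$ on $\cX$. Isotopies of $\mathbb P^1$ trivialize this situation locally over $C_m(\Sigma)$. By the decomposition theorem, the middle term is therefore a sum of shifted semisimple local systems. It follows that $W$ is semisimple. It also follows that the inclusion $W\subset R^np_*\cL$ is induced by a morphism $W[-n]\to Rp_*\cL$ in the derived category. The same holds for $W^*$.

Tensor these two morphisms and take global cohomology in degree $2n$. This gives a map
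\[
\End_G(W)=(W\otimes W^*)^G\to H^{2n}(\cX^{(2)},\cL\boxtimes\cL^*).
\]
It is injective, as we see by restricting to a fiber and using the K\"unneth formula. Since $m>2n(d+1)>4n$, Lemma~\ref{lem:moment} gives
\[
\dim\End_G(W)\le\dim\End_{\Pi_n}(H).
\]
The division algebra $\End_{\Pi_n}(H)$ acts faithfully on $W$ and commutes with $G$, so it equals $\End_G(W)$. A semisimple representation whose endomorphisms form a division algebra is irreducible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} A'Campo N., Tresses, monodromie et le groupe symplectique, \emph{Comment. Math. Helv.} \textbf{54} (1979), 318--327.

\bibitem{AK} Aomoto K., Kita M., Theory of hypergeometric functions, Springer, Tokyo, 2011.

\bibitem{BBD} Beilinson A., Bernstein J., Deligne P., Faisceaux pervers, \emph{Ast\'erisque} \textbf{100} (1982).

\bibitem{Bi} Bigelow S., Homological representations of the Iwahori--Hecke algebra, \emph{Geom. Topol. Monogr.} \textbf{7} (2004), 493--507.

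\bibitem{Bo} Borel A., Density and maximality of arithmetic subgroups, \emph{J. Reine Angew. Math.} \textbf{224} (1966), 78--89.

\bibitem{De} Deligne P., Th\'eorie de Hodge. II, \emph{Publ. Math. IH\'ES} \textbf{40} (1971), 5--57.

\bibitem{DM} Deligne P., Mostow G.D., Monodromy of hypergeometric functions and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} \textbf{63} (1986), 5--89.

\bibitem{FI} Forrester P.J., Ito M., Difference system for Selberg correlation integrals, \emph{J. Phys. A} \textbf{43} (2010), 175202.

\bibitem{GS} Griffiths P., Schmid W., Recent developments in Hodge theory: a discussion of techniques and results, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford University Press, Bombay, 1975, 31--127.

\bibitem{GLLM} Grunewald F., Larsen M., Lubotzky A., Malestein J., Arithmetic quotients of the mapping class group, \emph{Geom. Funct. Anal.} \textbf{25} (2015), 1493--1542.

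\bibitem{Ito} Ito M., $q$-Difference systems for the Jackson integral of symmetric Selberg type, \emph{SIGMA} \textbf{16} (2020), 113, arXiv:1910.08393.

\bibitem{Kan} Kaneko J., Selberg integrals and hypergeometric functions associated with Jack polynomials, \emph{SIAM J. Math. Anal.} \textbf{24} (1993), 1086--1110.

\bibitem{Katz} Katz N.M., Moments, monodromy, and perversity: a Diophantine perspective, Princeton University Press, 2005.

\bibitem{La} Lawrence R.J., Homological representations of the Hecke algebra, \emph{Comm. Math. Phys.} \textbf{135} (1990), 141--191.

\bibitem{Lo} Looijenga E., Prym representations of mapping class groups, \emph{Geom. Dedicata} \textbf{64} (1997), 69--83.

\bibitem{Ma} Margulis G.A., Discrete subgroups of semisimple Lie groups, Springer, Berlin, 1991.

\bibitem{Mc} McMullen C.T., Braid groups and Hodge theory, \emph{Math. Ann.} \textbf{355} (2013), 893--946.

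\bibitem{Mo} Mochizuki T., Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules. I, II, \emph{Mem. Amer. Math. Soc.} \textbf{185} (2007).

\bibitem{Pe} Petersen D., A spectral sequence for stratified spaces and configuration spaces of points, \emph{Geom. Topol.} \textbf{21} (2017), 2527--2555.

\bibitem{Ra1} Raghunathan M.S., Discrete subgroups of Lie groups, Springer, Berlin, 1972.

\bibitem{Ra2} Raghunathan M.S., A note on generators for arithmetic subgroups of algebraic groups, \emph{Pacific J. Math.} \textbf{152} (1992), 365--373.

\bibitem{Sab} Sabbah C., Polarizable twistor $\mathcal D$-modules, \emph{Ast\'erisque} \textbf{300} (2005).

\bibitem{Sar} Sarnak P., Notes on thin matrix groups, in Thin Groups and Superstrong Approximation, Cambridge University Press, 2014, 343--362.

\bibitem{SV} Schechtman V.V., Varchenko A.N., Arrangements of hyperplanes and Lie algebra homology, \emph{Invent. Math.} \textbf{106} (1991), 139--194.

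\bibitem{Ve1} Venkataramana T.N., On systems of generators of arithmetic subgroups of higher rank groups, \emph{Pacific J. Math.} \textbf{166} (1994), 193--212.

\bibitem{Ve2} Venkataramana T.N., Image of the Burau representation at $d$-th roots of unity, \emph{Ann. of Math.} \textbf{179} (2014), 1041--1083.

\bibitem{Ve3} Venkataramana T.N., Monodromy of cyclic coverings of the projective line, \emph{Invent. Math.} \textbf{197} (2014), 1--45.

\end{thebibliography}

\end{document}
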